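\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Black Holes Above the Horowitz-Myers Ground State]{The Sharp Lower Bound for the Energy of Black Holes Above the Horowitz-Myers Ground State}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $3\leq n\leq 7$ we find the sharp lower bound, in terms of horizon area, for the energy of an asymptotically locally hyperbolic $n$-manifold with toroidal infinity and scalar curvature at least $-n(n-1)$. The torus at infinity may be compressible, so that the energy may be negative. Below an explicit critical area, the energy exceeds that of the Horowitz-Myers soliton by at least a fixed multiple of the area. Above it, the Penrose inequality modeled on the Kottler black hole holds. The bound is optimal for every value of the area. No topological hypothesis is needed in dimension 3, and in higher dimensions the hypothesis is weaker than that of the Brendle-Hung theorem for the horizonless case. The proof combines a free boundary problem for a lapse function with a slicing by minimal hypersurfaces that controls volume.
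\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Two families of static solutions shape what is expected of the energy of an asymptotically locally hyperbolic manifold with toroidal infinity. The Kottler black holes have positive energy and suggest a Penrose inequality. The solitons of Horowitz and Myers have no horizon and negative energy. That they are the ground states was conjectured in \cite{HM} and proved by Brendle and Hung \cite{BH1,BH2}. Neither statement covers a black hole in a general toroidal background. A small black hole placed in a soliton leaves the energy negative, so the Penrose inequality is false in general. Accordingly, lower bounds that involve the horizon, such as that of Alaee, Hung, and Khuri \cite{AHK}, assume a topology which excludes the solitons. The Horowitz-Myers inequality, for its part, does not see the horizon at all. Here we find the sharp inequality that accounts for both effects.

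Fix $3\leq n\leq 7$ and $0<\delta\leq\frac12$. Let $(M,g)$ be a smooth, complete, connected, orientable $n$-manifold with compact and possibly empty boundary. We call it \textit{asymptotically locally hyperbolic with toroidal infinity} if outside a compact set it is diffeomorphic to $[r_0,\infty)\times T$, where $(T,\hat g)$ is a flat $(n-1)$-torus, and
\begin{equation}\label{asym}
g=r^{-2}dr^2+r^2\hat g+r^{2-n}\mathbf{m}+O_\infty(r^{-n-\delta}).
\end{equation}
Here $\mathbf m$ is a smooth symmetric 2-tensor on $T$. The symbol $O_\infty(r^{-b})$ denotes a tensor which is $O(r^{-b})$ together with each of its covariant derivatives, measured in the hyperbolic metric $r^{-2}dr^2+r^2\hat g$. The energy is
\begin{equation}
E=\frac{n}{|T|}\int_T\Tr_{\hat g}\mathbf m\,dA_{\hat g}.
\end{equation}
This is a multiple of the mass of \cite{CH}, normalized as in \cite{AHK} when $n=3$. The mean curvature $H$ of $\partial M$ is taken with respect to the unit normal $\nu$ pointing into $M$. Let $A(M)$ be the infimum of the areas of hypersurfaces enclosing $\partial M$. By the coarea formula,
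\begin{equation}\label{area}
A(M)=\inf\Big\{\int_M|\nabla\varphi|\,dV \;:\; \varphi \text{ is Lipschitz with compact support, } \varphi|_{\partial M}=1\Big\}.
\end{equation}
We set $a=A(M)/|T|$. If $\partial M$ is an outermost minimal hypersurface then $A(M)=|\partial M|$, and if $\partial M=\varnothing$ then $a=0$.

For $t>0$ put $\mu=(t/r)^n$. The two static families are given on $[t,\infty)\times T$ by
\begin{equation}\label{models}
g_{K}=\frac{dr^2}{r^2(1-\mu)}+r^2\hat g,\qquad\quad g_{HM}=g_K-r^2\mu\, dy^2.
\end{equation}
In the second case $y$ is arclength along a family of parallel closed geodesics of length $4\pi/(nt)$, which collapse smoothly at $r=t$. Both metrics take the form \eqref{asym} after a change of radial coordinate. The Kottler metric has a minimal boundary, with $a=t^{n-1}$ and $E=(n-1)t^n$. The soliton has $a=0$ and $E=-t^n$.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$, $3\leq n\leq 7$, be asymptotically locally hyperbolic with toroidal infinity, with $R_g\geq-n(n-1)$ and $H\leq0$ on $\partial M$. Assume that $H_1(T;\Q)\to H_1(M;\Q)$ has rank at least $n-3$. Let $\sigma\in(0,\infty]$ be such that every closed geodesic of $T$ which is contractible in $M$ has length at least $\sigma$, and set $t_\sigma=4\pi/(n\sigma)$. Then
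\begin{equation}\label{main}
E\geq\mathcal E_\sigma(a):=
\begin{cases}
\,n\,t_\sigma a-t_\sigma^n & \text{if } a\leq t_\sigma^{n-1},\\[2pt]
\,(n-1)\,a^{\frac{n}{n-1}} & \text{if } a\geq t_\sigma^{n-1}.
\end{cases}
\end{equation}
\end{theorem}

One may always take $\sigma$ to be the systole of $T$. The rank condition is empty when $n=3$, and the boundary may have any number of components of any topology. The graph of $\mathcal E_\sigma$ is obtained from the Kottler curve by replacing its initial part with the tangent line that passes through the soliton. No Kottler metric or soliton lies on the interior of this segment, but the bound cannot be improved there.

\begin{theorem}\label{thm:sharp}
For every $\sigma\in(0,\infty)$ and $a\geq0$ there are manifolds $(M_j,g_j)$ satisfying the hypotheses of Theorem \ref{thm:main}, whose tori at infinity have systole $\sigma$, such that $a_j\to a$ and $E_j\to\mathcal E_\sigma(a)$.
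\end{theorem}

In particular, the Penrose inequality $E\geq(n-1)a^{n/(n-1)}$ holds above the critical area $t_\sigma^{n-1}$, and has counterexamples at every smaller area. To interpret \eqref{main}, introduce the total energy $\mathsf E=E|T|/16\pi$, its value $\mathsf E_0$ for the soliton with parameter $t_\sigma$, and the entropy $\mathsf S=A(M)/4$. Since $\mathcal E_\sigma(a)=\sup_{t\geq t_\sigma}(nta-t^n)$, the theorem says that at each temperature $\Theta=nt/4\pi$ the free energy $\mathsf E-\Theta\mathsf S$ is at least the smaller of the free energies of the soliton and the Kottler black hole. At $\Theta=1/\sigma$ this becomes
\begin{equation}
\mathsf S\leq\sigma\,(\mathsf E-\mathsf E_0).
\end{equation}
The transition at this temperature was found by Surya, Schleich, and Witt \cite{SSW} by comparing the two explicit solutions, and it underlies the sparseness conditions for holographic field theories in \cite{Belin}. Theorem \ref{thm:main} shows that no other configuration in the class considered has lower free energy. The linear segment corresponds to coexistence of the two phases, as in the plasma balls of \cite{AMW}.

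When $\partial M=\varnothing$, inequality \eqref{main} is the Horowitz-Myers inequality. Brendle and Hung \cite{BH1} prove it under weaker decay assumptions than \eqref{asym}, but they require that a projection $T\to T^{n-2}$ extend over $M$, which forces rank at least $n-2$. Positivity of the energy in the presence of a boundary or of other ends, under hypotheses that make $T$ incompressible, is established in \cite{AHK,CGNP,GT}. For $n=3$ and minimal boundary, \cite{AHK} also gives $E\geq\mathcal C|\partial_1M|/|T|$ for a distinguished component $\partial_1M$, where $\mathcal C>0$ depends on a spacetime harmonic function. In that setting $\sigma=\infty$, and \eqref{main} reads $E\geq2a^{3/2}$. Penrose inequalities for locally hyperbolic ends were proposed in \cite{CS}. They have been proved for graphs \cite{dLG,GWWX}, and in terms of the supremum of a nonpositive mass aspect function by Lee and Neves \cite{LN}. For spherical infinity in dimension 3, a proof has recently been announced in \cite{OAI}. We do not classify the cases of equality in \eqref{main}, and we treat only the Riemannian problem. This covers time-symmetric data with negative cosmological constant and the umbilic data $k=-g$ of \cite{AHK}.

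The proof is guided by the Euclidean approach to black hole thermodynamics \cite{GH}. A lapse function $U$ which vanishes on a hypersurface $\Gamma$, with $|\nabla U|=nt/2$ there, defines a metric $g+U^2d\tau^2$ that closes up without a cone angle when $\tau$ has period $4\pi/(nt)$. If $\Delta U=nU$, then its scalar curvature is at least $-n(n+1)$, and its renormalized volume is a multiple of $E-nt|\Gamma|/|T|$. In general no such lapse vanishes on the horizon. We therefore leave $\Gamma$ free, and obtain it from an approximate solution of the one-phase problem of Alt and Caffarelli \cite{AC} on the double of $M$. The hypersurface $\Gamma$ need not be minimal, but its area is at least $A(M)$. This reduces Theorem \ref{thm:main} to the following estimate.

\begin{theorem}\label{thm:volume}
Let $(M,g)$ be asymptotically locally hyperbolic with toroidal infinity, satisfying the topological hypotheses of Theorem \ref{thm:main}, and let $t>0$ with $t\geq t_\sigma$. Suppose that $U$ is a smooth positive function with
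\begin{equation}\label{Uasym}
U=r-\tfrac12r^{1-n}\Tr_{\hat g}\mathbf m+O_\infty(r^{1-n-\delta}),
\end{equation}
such that $R_g-2U^{-1}\Delta U\geq-n(n+1)$ on $M$ and $UH+\partial_\nu U\leq nt/2$ on $\partial M$. Then
\begin{equation}
\lim_{\rho\to\infty}\Big(n\int_{\{r\leq\rho\}}U\,dV-\rho^n|T|\Big)\geq-\frac12t^n|T|.
\end{equation}
\end{theorem}

Here and below $\{r\leq\rho\}$ includes the compact part of the manifold. A sharp comparison for the renormalized volume of 3-manifolds with spherical infinity was obtained by Brendle and Chodosh \cite{BC}. Our proof uses the dimension reduction of Schoen-Yau \cite{SY} and Gromov-Lawson \cite{GL}, and ends with a variant of the two-dimensional argument of \cite{BH1}. The new point is that each slice is selected from a periodic family so that the renormalized volume does not increase. Such a family may leave gaps, and it may miss much of $\Gamma$. Gaps only add volume, which is why it helps to convert area into volume before slicing.

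Section \ref{sec2} introduces the warped products that occur in the reduction. The lowest dimensional cases are treated in Section \ref{sec3}, and the slicing is carried out in Section \ref{sec4}. The lapse is constructed in Section \ref{sec5}. Theorems \ref{thm:main} and \ref{thm:volume} are proved in Section \ref{sec6}, and the examples for Theorem \ref{thm:sharp} are given in Section \ref{sec7}.

\section{Warped Products and Their Topology}\label{sec2}

Fix $\beta>0$. It will be the length at infinity of the Euclidean time circle.

\begin{definition}\label{def}
Let $1\leq m\leq n$. Let $(\Sigma,g_\Sigma)$ be a complete orientable $m$-manifold with compact boundary and no compact components, which is the union of a compact set and finitely many ends. Let $X=\Sigma\times(\R/\Z)^{n+1-m}$ carry the metric $G=g_\Sigma+\sum_iw_i^2d\theta_i^2$, where the $w_i$ are smooth positive functions on $\Sigma$. We call $X$ admissible with base $\Sigma$ if the following hold.
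\begin{enumerate}
\item $R_G\geq-n(n+1)$.
\item The mean curvature of $\partial X$ with respect to the inner normal is at most $2\pi/w_1$.
\item Each end of $\Sigma$ has the form $[r_0,\infty)\times T_e$, where $(T_e,\hat g_e)$ is a flat $(m-1)$-torus, and over it
\begin{equation}
G=r^{-2}dr^2+r^2\gamma+r^{2-n}Q+O_\infty(r^{-n-\delta}),\qquad\gamma=\hat g_e+\sum_i\ell_i^2d\theta_i^2.
\end{equation}
Here the $\ell_i>0$ are constants depending on the end, $\ell_1=\beta$, and $Q$ is a smooth symmetric 2-tensor on the cross-section which is independent of the $\theta_i$ and satisfies $\Tr_\gamma Q=0$.
\end{enumerate}
\end{definition}

Because $Q$ is trace-free, the volume form is $(1+O(r^{-n-\delta}))r^{n-1}dr\,dV_\gamma$, and the level sets of $r$ have mean curvature $n+O(r^{-n-\delta})$. Write $|\partial_\infty X|$ for the total $\gamma$-volume of the cross-sections. Then the \textit{renormalized volume}
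\begin{equation}
\V(X)=\lim_{\rho\to\infty}\big(n\Vol\{r\leq\rho\}-\rho^n|\partial_\infty X|\big)
\end{equation}
exists, and it is additive over components. We will often use that differentiating a function on the cross-section along a unit vector gains a factor $r^{-1}$.

The last two slicings require no hypothesis, for the following reason.

\begin{lemma}\label{lem:top}
Let $\Sigma$ be a connected base. Suppose that $m=3$, or that $m=2$ and the total number of ends and boundary components is at least two. Then some class in $H^1(\Sigma;\Z)$ restricts nontrivially to every end.
\end{lemma}

\begin{proof}
Truncate the ends, so that each $T_e$ is a boundary component of a compact manifold $\Sigma_0$. It suffices to find a class for each end separately and take a generic integer combination. If $m=2$, use the class dual to an arc from $T_e$ to another boundary component. If $m=3$, the intersection form vanishes on the kernel of $H_1(\partial\Sigma_0;\Q)\to H_1(\Sigma_0;\Q)$. Hence this kernel does not contain $H_1(T_e;\Q)$, and some class is nonzero on $T_e$.
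\end{proof}

\section{An Integral Inequality}\label{sec3}

We first bound $\V$ when the base has dimension one or two. As in \cite{BH1}, the curvature inequality is tested against a function of the distance to the boundary. Here the distance is measured in a conformal metric, and Young's inequality brings in the volume.

\begin{proposition}\label{pro:2d}
Let $X$ be admissible with connected base $\Sigma$.
\begin{enumerate}
\item Suppose that $m=2$, $\partial\Sigma=\varnothing$, and $\Sigma$ has one end, whose cross-section has length $\ell$. Then $\V(X)\geq-\frac12\big(\frac{4\pi}{n\ell}\big)^n|\partial_\infty X|$ if $\Sigma\cong\R^2$, and $\V(X)\geq0$ otherwise.
\item If $m=1$, then $\V(X)\geq-\frac12\big(\frac{4\pi}{n\beta}\big)^n|\partial_\infty X|$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1) let $S=\Sigma$. In case (2) let $S=\Sigma\times\R/\Z$ with metric $g_\Sigma+w_1^2d\theta_1^2$. Then $X$ is a warped product over the surface $(S,g_S)$ with $n-1$ warping functions $w_i$. If $q$ is their geometric mean, then
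\begin{equation}
R_G=R_{g_S}-2\Delta\log q^{n-1}-|\nabla\log q^{n-1}|^2-\sum_i|\nabla\log w_i|^2.
\end{equation}
Replacing each of these $w_i$ by $q$ does not decrease $R_G$, and it preserves volumes and the mean curvatures of invariant hypersurfaces. The resulting metric is $q^2(h+\sum d\theta_i^2)$ with $h=q^{-2}g_S$. From now on all operations refer to $h$. With $p=\log q$ and $K$ the Gauss curvature, the conformal change formula in dimension $n+1$ gives
\begin{equation}\label{conf}
2K-2n\Delta p-n(n-1)|\nabla p|^2+n(n+1)q^2\geq0.
\end{equation}
If a curve in $S$ has unit normal $\mathbf n$ and geodesic curvature $\kappa$, the hypersurface over it has mean curvature $q^{-1}(\kappa+n\partial_{\mathbf n}p)$.

On each end $q=cr(1+r^{-n}q_1+O_\infty(r^{-n-\delta}))$, where $c$ is a constant and $q_1$ is a smooth function on the cross-section. For large $\rho$ let $S_\rho=\{q\leq\rho\}$, and let $\ell_\rho$ be the length of its outer boundary $\{q=\rho\}$. In each end this curve is a graph of $\log r$ over the cross-section, whose gradient and Hessian are $O(\rho^{-n-\delta})$ in the hyperbolic metric. The hypersurface over it thus has mean curvature $n+O(\rho^{-n-\delta})$, and its area is $\rho^n\ell_\rho$. It also follows that
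\begin{equation}\label{lim}
n\int_{S_\rho}q^{n+1}dA-\rho^n\ell_\rho\longrightarrow\V(X).
\end{equation}

Let $d$ be the distance in $S_\rho$ to the outer boundary, and let $l=\max d$. For $0<\lambda<\rho$, the integral $\int_\lambda^\rho(x^4-\lambda^nx^{4-n})^{-1/2}dx$ is continuous in $\lambda$, and tends to $\infty$ and $0$ at the two endpoints. Choose $\lambda$ so that it equals $l$. Then there is a smooth decreasing function $\bar q$ on $[0,l]$ with
\begin{equation}
(\bar q')^2=\bar q^4-\lambda^n\bar q^{4-n},\qquad\bar q(0)=\rho,\qquad\bar q(l)=\lambda.
\end{equation}
The function $\Phi=\bar q^{\,n-1}$ satisfies $\Phi'(l)=0$ and
\begin{equation}\label{ode}
2\Phi''=n(n-1)\big(\bar q^{\,n-3}(\bar q')^2+\bar q^{\,n+1}\big),\qquad
-2\Phi'(0)\leq2(n-1)\rho^n-(n-1)\lambda^n.
\end{equation}

We claim that, with $\chi$ the Euler characteristic of $S_\rho$ and $\mathbf n$ the outer normal,
\begin{equation}\label{FH}
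\int_{S_\rho}K\Phi(d)\,dA+\int_{\partial S_\rho}\kappa\,\Phi(d)\,ds\leq2\pi\chi\lambda^{n-1}-\Phi'(0)\ell_\rho-\int_{S_\rho}\Phi''(d)\,dA.
\end{equation}
Let $L(x)$ be the length of $\{d=x\}$. In case (1) the boundary is connected, and the Fiala-Hartman inequality applies \cite[Chapter 4]{SST}, \cite[Section 2]{BH1}. It states that $L(x)-Cx$ is nonincreasing for some $C$, and that $L'(x)\leq\int_{\{d>x\}}K\,dA-2\pi\chi$ almost everywhere. The latter therefore holds as an inequality of measures. Multiplying by $-\Phi'\geq0$, integrating by parts, and using the Gauss-Bonnet theorem gives \eqref{FH}. In case (2), $S_\rho$ is a rotationally symmetric annulus. It consists of one collar $\{0\leq d\leq l\}$ if $\Sigma$ is a half-line, and of two if $\Sigma$ is a line. On each collar the total curvature between parallels is $-\int L''$, with $L$ the length of the parallel in that collar. Two integrations by parts give equality in \eqref{FH}.

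Multiply \eqref{conf} by $\Phi(d)$ and integrate. After integrating $\Delta p$ by parts, use
\begin{align*}
2n\langle\nabla\Phi,\nabla p\rangle-n(n-1)\Phi|\nabla p|^2&\leq n(n-1)\bar q^{\,n-3}(\bar q')^2,\\
n(n+1)q^2\bar q^{\,n-1}&\leq2nq^{n+1}+n(n-1)\bar q^{\,n+1},
\end{align*}
together with \eqref{FH}. The bulk terms involving $\bar q$ cancel by \eqref{ode}, leaving
\begin{equation}
2\int_{\partial S_\rho}\Phi(d)(\kappa+n\partial_{\mathbf n}p)\,ds\leq4\pi\chi\lambda^{n-1}+2(n-1)\rho^n\ell_\rho-(n-1)\lambda^n\ell_\rho+2n\int_{S_\rho}q^{n+1}dA.
\end{equation}
The outer boundary contributes $2n\rho^n\ell_\rho+o(1)$ to the left side. An inner boundary occurs only when $\Sigma$ is a half-line. It lies at $d=l$ and has $g_S$-length $w_1$, so by Definition \ref{def}(2) it contributes at least $-4\pi\lambda^{n-1}$. Hence
\begin{equation}
n\int_{S_\rho}q^{n+1}dA-\rho^n\ell_\rho\geq\frac{n-1}{2}\lambda^n\ell_\rho-2\pi\chi'\lambda^{n-1}-o(1),
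\end{equation}
where $\chi'=1$ if $\Sigma$ is a plane or a half-line, and $\chi'\leq0$ in all other cases. If $\chi'\leq0$, then $\V(X)\geq0$ by \eqref{lim}. If $\chi'=1$, minimizing over $\lambda$ bounds the right side below by $-\frac12(4\pi/n\ell_\rho)^n\ell_\rho-o(1)$. In this case there is one end. Setting $\ell=\beta$ in case (2), we have $\ell_\rho\to\ell/c$ and $|\partial_\infty X|=c^{n-1}\ell$, and the result follows.
\end{proof}

\section{Slicing With Control of the Volume}\label{sec4}

The goal of this section is the following reduction step.

\begin{proposition}\label{pro:slice}
Let $X$ be admissible with base $\Sigma$ of dimension $m\geq2$, and let $\omega\in H^1(\Sigma;\Z)$ restrict nontrivially to every end. Then there is an admissible $X'$, with the same $\beta$ and with base $\Sigma'$ of dimension $m-1$, such that
\begin{equation}
|\partial_\infty X'|=|\partial_\infty X|,\qquad\quad\V(X')\leq\V(X).
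\end{equation}
The cross-section of each end of $\Sigma'$ is a totally geodesic subtorus of some $T_e$, tangent to the kernel of the parallel form representing $\omega$. There is a continuous map $\Sigma'\to\Sigma$ whose restriction to each cross-section is homotopic to this inclusion.
\end{proposition}

Represent $\omega$ by a smooth map $z:\Sigma\to\R/\Z$ which on each end is affine and independent of $r$. Let $\tilde\Sigma$ be the pullback of the covering $\R\to\R/\Z$. Then $z$ lifts to a real function on $\tilde\Sigma$, which the generating deck transformation increases by $1$. Each end of $\Sigma$ lifts to finitely many \textit{cylinders} $[r_0,\infty)\times T'\times\R$. On a cylinder $\hat g_e=\hat g'+L^2dz^2$, where $(T',\hat g')$ is a flat $(m-2)$-torus and $L$ is constant. Put $s=\log r$ and $k=n-\frac12$.

By the perimeter of $\Omega\subset\tilde\Sigma$ we mean the $G$-area of the hypersurface lying over the part of $\partial\Omega$ in the interior of $\tilde\Sigma$. This is the relative perimeter for a conformal metric on $\tilde\Sigma$. Since $m\leq7$, the standard regularity theory applies \cite{Gr,GJ,Si}. The boundary of a local minimizer is a smooth embedded hypersurface meeting $\partial\tilde\Sigma$ orthogonally, and it satisfies a uniform lower density bound. Sequences of local minimizers subconverge smoothly with multiplicity one. We begin with an ordered family of minimizers, in the spirit of \cite{Ba}.

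\begin{lemma}\label{lem:family}
There are locally perimeter minimizing sets $\Omega_c\subset\tilde\Sigma$, $c\in\Q$, with the following properties. All constants are independent of $c$.
\begin{enumerate}
\item $\Omega_c$ increases with $c$, and the deck transformation maps $\Omega_c$ to $\Omega_{c+1}$.
\item $\{z<c-C\}\subset\Omega_c\subset\{z<c+C\}$.
\item For large $r$, on each cylinder $\Omega_c=\{z<c+f_c\}$, where $f_c$ is a function on $[r_0,\infty)\times T'$ with $rf_c=O_\infty(r^{-k})$.
\end{enumerate}
\end{lemma}

\begin{proof}
On each cylinder define, for $s>s_0$,
\begin{equation}
\psi(s)=\frac1L\int_s^\infty\frac{e^{-x}\,dx}{\sinh k(x-s_0)}.
\end{equation}
Then $\psi\to\infty$ as $s\to s_0$, and $\psi=O(r^{-k-1})$ at infinity. The level sets of $z-\psi$ are annihilated by the form $\tanh k(s-s_0)\,Lr\,dz+\sech k(s-s_0)\,ds$. This form has unit length and bounded derivatives in the hyperbolic metric. The corresponding $G$-unit normal $\xi$ therefore satisfies
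\begin{equation}
\operatorname{div}_G\xi=\big(n-k\tanh k(s-s_0)\big)\sech k(s-s_0)+O(r^{-n}).
\end{equation}
The first term is at least $\frac12e^{-n(s-s_0)}$, so $\operatorname{div}_G\xi>0$ if $s_0$ is large. By the divergence theorem, if a set meets $B_c^+=\{s>s_0,\ z>c+\psi\}$ in a bounded set of positive volume, then removing $B^+_c$ strictly decreases its perimeter. The same holds for adjoining $B_c^-=\{s>s_0,\ z<c-\psi\}$.

For large $\rho$ and $Z$, minimize the perimeter in $\{r\leq\rho\}$ among sets that agree with $\{z<c\}$ on $\{r>\rho\}\cup\{|z-c|>Z\}$. Any minimizer $\Omega$ contains $B_c^-$ and misses $B_c^+$. Let $r_1=2e^{s_0}$. Replacing $\Omega$ by $\{z<c\}$ inside $\{r<2r_1\}$ shows that the perimeter of $\Omega$ in this region is bounded independently of $c$, $\rho$, and $Z$. By the density bound, the values of $z$ on $\partial\Omega\cap\{r\leq r_1,\ |z-c|<Z-1\}$ are covered by a bounded number of unit intervals.

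Every point of $\{r\leq r_1\}$ can be joined to $\{r=r_1\}$ by a path in this region along which $z$ varies by less than a fixed constant $C_0$. If $Z$ is large, we can choose $c'$ with $C_0+1+\psi(\log r_1)<c'-c\leq C$ such that $\partial\Omega$ misses $\{r\leq r_1,\ |z-c'|\leq C_0+1\}$. Following these paths into $B_c^+$ shows that $\Omega$ misses a neighborhood of $\{z=c'\}$. The part of $\Omega$ in $\{z>c'\}$ could then be discarded, so it is empty. Arguing in the same way from below gives (2). Fix $Z>C+1$, so that the constraint involving $Z$ is inactive.

The inequality $\operatorname{Per}(\Omega\cap\Omega')+\operatorname{Per}(\Omega\cup\Omega')\leq\operatorname{Per}(\Omega)+\operatorname{Per}(\Omega')$ shows that for each $c$ there is a smallest minimizer, and that these increase with $c$. They are permuted by the deck transformation. Let $\rho\to\infty$ along a diagonal sequence to obtain $\Omega_c$.

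On a cylinder, $\partial\Omega_c$ lies within distance $O(r^{-k})$ of $\{z=c\}$. The mean curvature of $\{z=c\}$ is $O_\infty(r^{-n-\delta})$, since $Q$ has no radial components and contributes only through its tangential derivatives. De Giorgi's flatness theorem and elliptic estimates now give (3).
\end{proof}

\begin{lemma}\label{lem:gap}
There are $r_2$ and $C$ such that, for all rational $c<c'$, the function $\varphi=1+(f_{c'}-f_c)/(c'-c)$ satisfies $\varphi\geq1-Cr^{-n-\delta}$ for $r\geq r_2$. If $\varphi\leq\Lambda$ on $\{r=r_2\}$, then $\varphi=1+O_\infty(r^{-n-\delta})$ with constants depending only on $\Lambda$.
\end{lemma}

\begin{proof}
We have $\varphi\geq0$, and $\varphi\to1$ at infinity. Subtracting the minimal surface equations of the two graphs gives $\mathcal L\varphi=0$, where
\begin{equation}
\mathcal L=\partial_s^2+(n+1)\partial_s+r^{-2}\Delta_{\hat g'}+O_\infty(r^{-n})*\nabla^2+O_\infty(r^{-n})*\nabla+O_\infty(r^{-n-\delta}).
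\end{equation}
Indeed, the first three terms form the linearization for the hyperbolic metric. Their coefficients are perturbed by $O_\infty(r^{-n})$ through the metric, and by $O_\infty(r^{-2k})$ through the slope. The zeroth order coefficient is, up to a constant, an average of the derivative $r^{-1}\partial_z$ of the mean curvature operator, taken at fixed slope and Hessian. This operator is the sum of three parts: a part independent of $z$, the mean curvature of $\{z=\mathrm{const}\}$, and terms of size $O_\infty(r^{-n-k})$. This gives the stated order.

It follows that
\begin{equation}
\mathcal L(1\pm Br^{-n-\delta})=\mp B\big((n+\delta)(1-\delta)+o(1)\big)r^{-n-\delta}+O(r^{-n-\delta}).
\end{equation}
For large $r_2$ and $B\geq r_2^{n+\delta}$, these functions are a supersolution and a subsolution on $\{r\geq r_2\}$. The supersolution is positive, so the maximum principle holds. The subsolution with $B=r_2^{n+\delta}$ vanishes at $r_2$, which gives the lower bound. The supersolution and Schauder estimates give the second assertion.
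\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:slice}]
Fix $j\in\mathbb N$. For $c=0,\frac1j,\dots,\frac{j-1}{j}$, let $D$ be the part of the total space lying over $\Omega_{c+1/j}\setminus\Omega_c$. By Lemma \ref{lem:family} these $j$ sets tile a fundamental domain. The numbers
\begin{equation}
\V(D):=\lim_{\rho\to\infty}\big(nj\Vol(D\cap\{r\leq\rho\})-\rho^n|\partial_\infty X|\big)
\end{equation}
exist by part (3) of that lemma, and their average is $\V(X)$. Choose $c_j$ such that the corresponding set $D_j$ has $\V(D_j)\leq\V(X)$. Let $\varphi_j$ be the function of Lemma \ref{lem:gap} for $c_j$ and $c_j+\frac1j$. Then
\begin{align}\label{VD}
\begin{split}
\V(D_j)={}&nj\Vol(D_j\cap\{r\leq r_2\})-r_2^n|\partial_\infty X|\\
&+n\int_{\{r>r_2\}}\Big(\varphi_j\big(1+O(r^{-n-\delta})\big)-1\Big)r^{n-1}dr\,d\varsigma,
\end{split}
\end{align}
where $d\varsigma$ is $L$ times the flat measure on $T'\times(\R/\Z)^{n+1-m}$, summed over the cylinders. Its total mass is $|\partial_\infty X|$. By Lemma \ref{lem:gap} the integrand is at least $-Cr^{-1-\delta}$. Consequently $j\Vol(D_j\cap\{r\leq\rho\})$ is bounded independently of $j$, for each $\rho$.

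Along a subsequence, then, $c_j\to c_\infty$, and both $\Omega_{c_j}$ and $\Omega_{c_j+1/j}$ converge to the same minimizer $\Omega$. Let $\Sigma'$ be the union of the noncompact components of $\partial\Omega$. Let $Y=\Sigma'\times(\R/\Z)^{n+1-m}$, which is a minimal hypersurface, and let $\upsilon$ be its unit normal pointing out of $\Omega$.

Choose a vector field transverse to $\Sigma'$ which is tangent to $\partial\tilde\Sigma$ and equals $\partial_z$ for large $r$. Using its flow, write the two nearby hypersurfaces as graphs over compact parts of $\Sigma'$. The difference of the graph functions, multiplied by $j$, is nonnegative and locally bounded in $L^1$. It solves a linear elliptic equation with an oblique boundary condition and convergent coefficients. Hence it subconverges smoothly. The normal component $v\geq0$ of the limit satisfies
\begin{equation}\label{jacobi}
\Delta_Yv+\big(\mathrm{Ric}_G(\upsilon,\upsilon)+|II_Y|^2\big)v=0\ \text{ on }Y,\qquad
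\partial_{\mathbf n}v=\langle\nabla_\upsilon\mathbf n,\upsilon\rangle v\ \text{ on }\partial Y,
\end{equation}
where $\mathbf n$ is the outer normal of $\partial X$. In particular the $\varphi_j$ are bounded on $\{r=r_2\}$. By Lemma \ref{lem:gap}, on the cylinders
\begin{equation}
v=\varphi\,\langle\partial_z,\upsilon\rangle,\qquad\varphi=1+O_\infty(r^{-n-\delta}).
\end{equation}
Every component of $\Sigma'$ has an end, so $v>0$ by the strong maximum principle and the Hopf lemma.

Let $X'=Y\times\R/\Z$ with $G'=G|_Y+v^2d\theta^2$. We check the three conditions of Definition \ref{def}. The Gauss equation and \eqref{jacobi} give
\begin{equation}
R_{G'}=R_Y-2v^{-1}\Delta_Yv=R_G+|II_Y|^2\geq-n(n+1).
\end{equation}
The boundary condition in \eqref{jacobi} says that $\partial X'$ has the same mean curvature as $\partial X$, and $w_1$ is unchanged. On a cylinder, $Y$ is a graph of slope $O_\infty(r^{-k})$ with $2k\geq n+\delta$. Hence $G|_Y$ has the required expansion, with $\gamma$ and $Q$ restricted to $\{z=c_\infty\}$, and
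\begin{equation}
v^2=r^2\big(L^2+r^{-n}Q(\partial_z,\partial_z)+O_\infty(r^{-n-\delta})\big).
\end{equation}
Thus the new tensor $Q'$ has the same trace as $Q$. So $X'$ is admissible, and $|\partial_\infty X'|=|\partial_\infty X|$.

Finally, the volume form of $X'$ is $v\,dV_Y\,d\theta$. The first term of \eqref{VD} has lower limit at least $n\int_{Y\cap\{r\leq r_2\}}v$, and the last term converges by dominated convergence. Therefore $\V(X')\leq\liminf\V(D_j)\leq\V(X)$. The map $\Sigma'\to\Sigma$ is the restriction of the covering projection.
\end{proof}

\section{The Free Boundary Problem for the Lapse}\label{sec5}

In this section $(N,g)$ is asymptotically locally hyperbolic with toroidal infinity, and no curvature condition is imposed. Let $P$ be a smooth function with $1\leq P\leq n$ which equals $n$ outside a compact set. Let $V_0$ be supported in the end and equal to $r-\frac12r^{1-n}\Tr_{\hat g}\mathbf m$ for large $r$. A computation from \eqref{asym} gives $(\Delta-n)V_0=O_\infty(r^{1-n-\delta})$, and $r^{1-n-\delta}$ is a strict supersolution of $\Delta-n$ near infinity. Hence there is a unique $V$ with expansion \eqref{Uasym} such that
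\begin{equation}
\Delta V=PV\ \text{ on }N,\qquad V=0\ \text{ on }\partial N.
\end{equation}
It is positive in the interior. Any function $U$ with expansion \eqref{Uasym} satisfies
\begin{equation}\label{flux}
\int_{\{r=\rho\}}\partial_\nu U\,dA=\rho^n|T|+\tfrac12E|T|+o(1),
\end{equation}
where $\nu$ points towards infinity.

\begin{proposition}\label{pro:lapse}
Suppose that $\partial N\neq\varnothing$, and let $\kappa_1=\max_{\partial N}|\nabla V|$. Given $\kappa_0>0$ and $\eta>0$, there is a smooth function $U\leq V$ with expansion \eqref{Uasym} such that $U<0$ on $\partial N$ and $\Delta U=PU$ on $\{U\geq0\}$. Moreover, on $\Gamma=\{U=0\}$,
\begin{equation}
0<|\nabla U|\leq\sqrt{\kappa_0^2+\kappa_1^2}+\eta,\qquad\quad\int_\Gamma|\nabla U|\,dA\geq\kappa_0A(N)-\eta.
\end{equation}
\end{proposition}

We use the regularization of the one-phase problem from \cite{BCN}, so that no regularity theory for free boundaries is needed. Fix a smooth $f\geq0$ supported in $(0,1)$ with $\int f=\kappa_0^2/2$. For $0<\varepsilon<1$ put $f_\varepsilon(x)=\varepsilon^{-1}f(x/\varepsilon)$ and $F_\varepsilon(x)=\int_0^xf_\varepsilon$. Consider on $H_0^1(N)$ the functional
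\begin{equation}
J(u)=\int_N\big(|\nabla u|^2+Pu^2+2F_\varepsilon(V-u)-\kappa_0^2\big)\,dV.
\end{equation}
The term $2F_\varepsilon(V-u)-\kappa_0^2$ lies in $[-\kappa_0^2,0]$ and vanishes unless $u>V-1$. Where $V>1$ it is thus bounded in absolute value by $\kappa_0^2u^2/(V-1)^2$. It follows that $J$ is weakly lower semicontinuous and that $J(u)\geq\frac12\|u\|_{H^1}^2-C$. Here and below, constants do not depend on $\varepsilon$. Let $u$ be a minimizer. Then $W=V-u$ is smooth, and
\begin{equation}\label{Weq}
\Delta W=PW+f_\varepsilon(W)\ \text{ on }N,\qquad W=0\ \text{ on }\partial N.
\end{equation}

\begin{lemma}\label{lem:C0}
We have $0\leq W\leq V$ and $V-W\leq C$.
\end{lemma}

\begin{proof}
Since $(-\Delta+P)u\geq0$, we have $u\geq0$. Since $J(u)\leq J(0)\leq0$, the $H^1$ norm of $u$ is bounded. For $x>0$, comparison with $\min(u,x)$ gives
\begin{equation}
\|(u-x)_+\|_{H^1}^2\leq\int_{\{u>x\}}\big(|\nabla u|^2+P(u^2-x^2)\big)dV\leq\kappa_0^2\Vol\{u>x\}.
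\end{equation}
The Sobolev inequality holds on $N$, which has bounded geometry, so Stampacchia's iteration yields $u\leq C$. The set $\{W<0\}$ is now bounded, and $\Delta W=PW$ on it. Hence it is empty.
\end{proof}

Fix $r_3$, independent of $\varepsilon$, so that $W\geq2$ on $\{r\geq r_3\}$. Let $\mathcal K=\{r\leq r_3\}$ and $\mathcal K'=\{r\leq2r_3\}$. Outside $\mathcal K$ equation \eqref{Weq} is linear, so $u=O_\infty(r^{1-n-\delta})$ and $W$ has the expansion \eqref{Uasym}. The next estimate is of the type introduced by Modica \cite{Mo}.

\begin{lemma}\label{lem:grad}
On $\mathcal K'$ we have $|\nabla W|^2\leq\kappa_0^2+\kappa_1^2+CW$.
\end{lemma}

\begin{proof}
Let $\vartheta(x)=\kappa_1^2+Bx-B'x^2$, $\Psi=2F_\varepsilon+\vartheta$, and $\mathcal Z=|\nabla W|^2-\Psi(W)$. We will choose $B'$ first. We then take $B$ so large that $\vartheta'(x)>2nx$ and $\vartheta(x)\geq\kappa_1^2+Bx/2$ for $0\leq x\leq\max_{\mathcal K'}V$.

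On $\partial N$ we have $|\nabla W|\leq\kappa_1$, because $0\leq W\leq V$. On $\{r=2r_3\}$ we have $W\geq2$, and $|\nabla W|\leq C$ by interior estimates. So $\mathcal Z\leq0$ on $\partial\mathcal K'$ if $B$ is large.

Suppose that $\mathcal Z$ has a positive interior maximum. At that point $|\nabla W|>\kappa_1>0$. The equation $\nabla\mathcal Z=0$ shows that $\Psi'/2$ is an eigenvalue of $\nabla^2W$. In the Bochner formula the terms containing $f_\varepsilon'$ cancel, and we obtain
\begin{align}
\begin{split}
\Delta\mathcal Z&\geq\Psi'\big(\tfrac12\Psi'-f_\varepsilon(W)-PW\big)+(2B'-C_1)|\nabla W|^2\\
&=(2f_\varepsilon+\vartheta')\big(\tfrac12\vartheta'-PW\big)+(2B'-C_1)|\nabla W|^2,
\end{split}
\end{align}
where $C_1=2\max_{\mathcal K'}(|\mathrm{Ric}|+\kappa_1^{-1}V|\nabla P|)$. With $B'=C_1+1$ this is positive, which is a contradiction. Hence $\mathcal Z\leq0$.
\end{proof}

\begin{lemma}\label{lem:mass}
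The quantity $\mathcal M=\int_Nf_\varepsilon(W)\,dV+\int_{\partial N}\partial_\nu W\,dA$ satisfies $\liminf_{\varepsilon\to0}\mathcal M\geq\kappa_0A(N)$.
\end{lemma}

\begin{proof}
Both terms of $\mathcal M$ are nonnegative. Let $\tau=\sqrt\varepsilon$. Testing \eqref{Weq} against $(\tau-W)_+$ gives
\begin{equation}
I:=\int_{\{W<\tau\}}|\nabla W|^2dV\leq\tau\mathcal M+C\tau^2.
\end{equation}
Let $\phi=\zeta\min(W,\tau)$, where $0\leq\zeta\leq1$ is a fixed cutoff function which equals $1$ on $\mathcal K$ and is supported in $\mathcal K'$. By minimality and the equation for $u$,
\begin{equation}
0\leq J(u+\phi)-J(u)=\int_N\Big(|\nabla\phi|^2+P\phi^2+2f_\varepsilon(W)\phi-2\big(F_\varepsilon(W)-F_\varepsilon(W-\phi)\big)\Big)dV.
\end{equation}
The difference $F_\varepsilon(W)-F_\varepsilon(W-\phi)$ is nonnegative, and it equals $\kappa_0^2/2$ on $\{\varepsilon<W<\tau\}$. Also $\phi\leq\varepsilon$ on the support of $f_\varepsilon(W)$. Hence $\kappa_0^2\Vol\{\varepsilon<W<\tau\}\leq I+2\varepsilon\mathcal M+C\tau^2$. Applying \eqref{area} to a truncation of $W$, we find
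\begin{align}
\begin{split}
2\kappa_0(\tau-\varepsilon)A(N)&\leq2\kappa_0\int_{\{\varepsilon<W<\tau\}}|\nabla W|\,dV\leq I+\kappa_0^2\Vol\{\varepsilon<W<\tau\}\\
&\leq2(\tau+\varepsilon)\mathcal M+C\tau^2.
\end{split}
\end{align}
Divide by $2\tau$ and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:lapse}]
Let $w$ solve $\Delta w=Pw$, with $w=1$ on $\partial N$ and $w=O_\infty(r^{1-n-\delta})$. Then $0<w\leq1$. Choose $C_2$ with $C_2w\geq1$ on $\mathcal K$. Choose a regular value $\alpha\in(C_2\varepsilon,2C_2\varepsilon)$ of $W/w$, and set $U=W-\alpha w$.

For small $\varepsilon$ we have $\{U\leq0\}\subset\mathcal K$, and $W>\varepsilon$ on $\{U\geq0\}$. Thus $\Delta U=PU$ on $\{U\geq0\}$, and $0$ is a regular value of $U$. On $\Gamma$ we have $W\leq\alpha$, so the gradient bound follows from Lemma \ref{lem:grad}. The divergence theorem on $\{U<0\}$, which contains the support of $f_\varepsilon(W)$, gives
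\begin{equation}
\int_\Gamma|\nabla U|\,dA=\int_{\{U<0\}}\big(PW+f_\varepsilon(W)-\alpha Pw\big)dV+\int_{\partial N}\partial_\nu(W-\alpha w)\,dA\geq\mathcal M-C\varepsilon.
\end{equation}
Now apply Lemma \ref{lem:mass} and take $\varepsilon$ small.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:volume}}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Set $\beta=4\pi/(nt)$, and let $X=M\times\R/\Z$ with $G=g+\beta^2U^2d\theta_1^2$. Its scalar curvature is $R_g-2U^{-1}\Delta U$. The mean curvature of its boundary is $H+U^{-1}\partial_\nu U\leq2\pi/(\beta U)$. By \eqref{Uasym}, $Q=\mathbf m-(\Tr_{\hat g}\mathbf m)\beta^2d\theta_1^2$, which is trace-free. So $X$ is admissible, and we must show that
\begin{equation}\label{goal}
\V(X)\geq-\tfrac12t^n|\partial_\infty X|.
\end{equation}
By Proposition \ref{pro:slice} and additivity, it suffices to prove \eqref{goal} for each component that remains after slicing.

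Choose $\omega_1,\dots,\omega_{n-3}\in H^1(M;\Z)$ whose restrictions to $T$ are linearly independent. Apply Proposition \ref{pro:slice} successively to their pullbacks. After $i$ steps, each cross-section is a subtorus of $T$ tangent to the common kernel of $\omega_1,\dots,\omega_i$, so $\omega_{i+1}$ is nontrivial on it. We arrive at a base of dimension 3. By Lemma \ref{lem:top} we may slice once more. This gives a surface which maps to $M$, and whose cross-sections are closed geodesics of $T$.

Consider a component of this surface. If it has one end and no boundary, apply Proposition \ref{pro:2d}(1). When the component is a plane its cross-section is contractible in $M$, so $\ell\geq\sigma$ and $4\pi/(n\ell)\leq t_\sigma\leq t$. Thus \eqref{goal} holds for such a component. For any other component, Lemma \ref{lem:top} allows a final slicing, and \eqref{goal} follows from Proposition \ref{pro:2d}(2).
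\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $t>0$ with $t\geq t_\sigma$. It suffices to show that
\begin{equation}\label{free}
E\geq nta-t^n.
\end{equation}
If $\partial M=\varnothing$, apply Theorem \ref{thm:volume} to the function $V$ of Section \ref{sec5} with $N=M$ and $P=n$. Since $nV=\Delta V$, formula \eqref{flux} gives \eqref{free}. From now on assume that $\partial M\neq\varnothing$, and let $\eta>0$ be small.

We first smooth the double of $M$, by a standard construction (compare \cite{BaH}). A $C^2$-small conformal change supported near $\partial M$ makes $H<0$. In a collar $0\leq x\leq x_0$ the metric is then $dx^2+g_x$, and the level sets have mean curvature $H_x<0$ and second fundamental form $II_x$. On the doubled collar consider $dx^2+g_{\phi(x)}$, where $\phi(x)=\epsilon\log(2\cosh(x/\epsilon))$. Its scalar curvature is
\begin{equation}
R_g+(1-\phi'^2)\big(2\partial_xH_x+H_x^2+|II_x|^2\big)-2\phi''H_x,
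\end{equation}
where the geometric quantities are evaluated at $\phi(x)$. Since $\phi''=\epsilon^{-1}(1-\phi'^2)$, this is at least $R_g$ for small $\epsilon$. As $\epsilon\to0$, $\phi$ tends to $|x|$ uniformly, and smoothly away from $0$. So $\phi$ may be changed to $|x|$ near $|x|=x_0$ with a small error. We obtain a smooth metric $g_\eta$ on the double which lies within a factor $1+\eta$ of $g$, equals $g$ outside a fixed collar, and has $R_{g_\eta}\geq-n(n-1)-2\eta$. Let $0\leq\zeta\leq1$ be a fixed compactly supported function equal to $1$ on that collar, and set $P=n-\eta\zeta$. Then
\begin{equation}\label{RP}
R_{g_\eta}-2P\geq-n(n+1).
\end{equation}

Let $N$ be the double with the part $\{r>r_*\}$ of the second end removed. Given a test function $\varphi$ for $A(N)$, extend it by $1$ to the removed part. If $p\mapsto\bar p$ denotes the reflection, then $\varphi(p)+1-\varphi(\bar p)$ is a test function for $A(M)$. Therefore $A(N)\geq(1-C\eta)A(M)$.

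Take $V_0$ to be supported in the first end, away from the support of $\zeta$. The maximum principle gives $|V-V_0|\leq C$, with $C$ independent of $\eta$ and $r_*$. On the second end $r^{-1}$ is a supersolution, so $V\leq C/r$ there. The boundary gradient estimate then gives $\kappa_1\leq C/r_*$.

Fix $0<\kappa_0<nt/2$, and take $r_*$ so large and $\eta$ so small that $\sqrt{\kappa_0^2+\kappa_1^2}+\eta<nt/2$. Let $U$ be given by Proposition \ref{pro:lapse}. By the maximum principle $\{U>0\}$ is connected. For small $\alpha>0$, the set $M'=\{U\geq\alpha\}$ is a connected manifold whose boundary converges smoothly to $\Gamma$ as $\alpha\to0$. Hence $UH+\partial_\nu U<nt/2$ on $\partial M'$ for small $\alpha$. The folding map $M'\to M$ is the identity on the end, so $M'$ inherits the rank condition and the bound $\sigma$. In view of \eqref{RP}, Theorem \ref{thm:volume} applies to $(M',g_\eta,U)$. Writing $nU=\Delta U+\eta\zeta U$ and using \eqref{flux}, we obtain
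\begin{align}
\begin{split}
-\tfrac12t^n|T|&\leq\lim_{\rho\to\infty}\Big(n\int_{\{U>0,\ r\leq\rho\}}U\,dV-\rho^n|T|\Big)\\
&=\tfrac12E|T|-\int_\Gamma|\nabla U|\,dA+\eta\int_{\{U>0\}}\zeta U\,dV\\
&\leq\tfrac12E|T|-\kappa_0A(M)+C\eta.
\end{split}
\end{align}
In the last step we used that $U\leq V\leq C$ on the support of $\zeta$. Letting $\eta\to0$ and then $\kappa_0\to nt/2$ gives \eqref{free}.
\end{proof}

\section{An Example}\label{sec7}

Here we prove Theorem \ref{thm:sharp}. Let $t=t_\sigma$. On the cubic torus of side $\sigma$, the soliton gives equality in \eqref{main} when $a=0$, and the Kottler metrics do so when $a\geq t^{n-1}$. It remains to treat $a=bt^{n-1}$ with $0<b<1$. We place a Kottler region next to a soliton region on a long torus, and show that the two walls between them cost a bounded amount of total energy.

Let $T_L$ be the rectangular torus with coordinates $y,x_1,\dots,x_{n-3}$ of period $\sigma$, and $z$ of large period $L$. Let $\chi(z)\in[0,1]$ vanish on an arc of length $bL$. Let it equal $1$ on the complementary arc, apart from two transition intervals of unit length on which it has a fixed profile. With $\mu=(t/r)^n$, set
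\begin{equation}
g_L=\frac{dr^2}{r^2(1-\mu)}+r^2\big((1-\chi\mu)dy^2+|dx|^2+dz^2\big),\qquad r\geq t.
\end{equation}
This is the Kottler metric where $\chi=0$ and the soliton where $\chi=1$. Remove a fixed bounded neighborhood of the part of $\{r=t\}$ over each transition interval. Choose it invariant in $x$ and $y$, with boundary that joins the Kottler horizon smoothly and meets the axis of the soliton along $z=\mathrm{const}$. This leaves a smooth manifold $M_L$, whose boundary is minimal outside two compact pieces that do not depend on $L$. The coordinates $x$ and $z$ are globally defined, so the rank condition holds.

The function $R_{g_L}+n(n-1)$ vanishes except over the transition intervals, where it is $O(r^{-n-2})$. Indeed, the terms without $z$-derivatives that are linear in $\mu$ are affine in $\chi$ and vanish for $\chi=0,1$. The remaining terms are $O(\mu^2)+O(r^{-2}\mu)$.

We correct both errors by a conformal factor. Let $\psi=(r+1)^{-n}$ and $\varkappa=r/(r+1)$. Since $\psi$ is decreasing, the factor $1-\chi\mu$ only decreases $\Delta\psi$, and
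\begin{equation}
(n-\Delta)\psi\geq n\Big(1-(n+1)\varkappa^2(1-\mu)+n\varkappa\big(1-\tfrac\mu2\big)\Big)\psi\geq\frac{n\psi}{r+1}.
\end{equation}
The last inequality is affine in $\mu$, and is easily checked at $\mu=0$ and $\mu=1$. Choose $\zeta(z)>0$ equal to $1$ near the transition intervals and the removed sets, with $|\zeta''|\leq\epsilon_0\zeta$ and $\int\zeta\,dz\leq C$ independently of $L$. For small fixed $\epsilon_0$, the function $\psi\zeta$ satisfies $(n-\Delta)(\psi\zeta)\geq\psi\zeta/(r+1)$. Its normal derivative vanishes on the Kottler horizon. Modify it in a fixed compact neighborhood $\mathcal K$ of the two boundary pieces, to obtain $\Phi>0$ with
\begin{equation}
\tfrac{2(n-1)}{n-2}\,\partial_\nu\Phi+2|H|\Phi\leq0\quad\text{ on }\partial M_L.
\end{equation}

Let $u=1+\Lambda\Phi$ and $\tilde g_L=u^{4/(n-2)}g_L$. If $\Lambda\Phi\geq1$ on $\mathcal K$, then $\partial M_L$ has nonpositive mean curvature in $\tilde g_L$. The condition $R_{\tilde g_L}\geq-n(n-1)$ reads
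\begin{equation}\label{yam}
-\tfrac{4(n-1)}{n-2}\Delta u+R_{g_L}u+n(n-1)u^{\frac{n+2}{n-2}}\geq0.
\end{equation}
By convexity, the left side is at least $\frac{4(n-1)}{n-2}\Lambda(n-\Delta)\Phi+(R_{g_L}+n(n-1))u$. For $\Lambda\geq1$ this is nonnegative outside a fixed compact neighborhood of the walls. On that neighborhood the last term of \eqref{yam} dominates when $\Lambda$ is large. So \eqref{yam} holds with $\Lambda$ independent of $L$.

Put $e=4\Lambda\zeta/(n-2)$. In the coordinate $\tilde r=r\big(1-\frac{t^n+e}{2n}r^{-n}\big)$, the metric $\tilde g_L$ has the form \eqref{asym} with
\begin{equation}
\mathbf m=\Big(\frac{t^n+e}{n}+e\Big)\hat g-\chi t^ndy^2.
\end{equation}
Averaging its trace gives
\begin{equation}
E_L=nbt^n-t^n+O(L^{-1})=\mathcal E_\sigma(a)+O(L^{-1}).
\end{equation}
Since $u\geq1$, integrating $|\nabla\varphi|$ in \eqref{area} along the radial lines that leave the Kottler horizon gives $a_L\geq bt^{n-1}-O(L^{-1})$. On the other hand, $\mathcal E_\sigma(a_L)\leq E_L$ by Theorem \ref{thm:main}, and $\mathcal E_\sigma$ is strictly increasing. Hence $a_L\to a$, which completes the proof of Theorem \ref{thm:sharp}.

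\end{document}
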